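\documentclass[a4paper,10pt]{amsart}
\numberwithin{equation}{section}
\usepackage{mathtools,amssymb,enumitem,mathrsfs}
\usepackage[margin=24mm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\setitemize{leftmargin=*}
\setenumerate{leftmargin=*,label=\textup{(\arabic*)}}

\theoremstyle{plain}
\newtheorem{mtheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\sln}[1]{\mathfrak{sl}_{#1}}
\newcommand{\VV}{\mathsf{V}}
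\newcommand{\LL}{\mathsf{L}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\VA}{\mathsf{A}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\VC}{\mathsf{C}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\GG}{\mathsf{G}}\newcommand{\UU}{\mathsf{U}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\no}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cl}{Cl}

\title[Inverse reduction by localisation]{Inverse reduction by localisation:\\ the simple weak modules of affine vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

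\begin{abstract}
Inverse quantum hamiltonian reduction builds modules over an affine vertex algebra from modules over a W-algebra and free fields. We prove that it reaches every simple module, with no hypothesis on weights, multiplicities or energy. For $\sln{n}$, every nilpotent element and every level, we construct the inverse reduction as a chain of localisations. It descends to the simple quotients whenever the reduction of the simple affine vertex algebra is non-zero. Every simple weak module of the latter is then the socle of a unique simple module over the tensor product of the W-algebra and the free fields. The same holds for the minimal W-algebra of any simple Lie algebra. At each admissible level for $\sln{n}$, it follows that a simple weak module is determined by a simple module of a rational W-algebra, finitely many integers and a simple module over a localised Weyl algebra. We also prove that the relaxed highest-weight modules built in this way from holonomic modules are generically simple.
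\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

At a non-integral admissible level $k$, the simple affine vertex algebra $\LL_k(\g)$ has finitely many simple highest-weight modules \cite{Ara16}, but these form only a small part of its representation theory. The standard module formalism of logarithmic conformal field theory \cite{CR} proposes to organise the rest around a family of generically simple ``standard'' modules, inside which all the simple modules can be found.

For $\sln{2}$ and $\mathfrak{osp}(1|2)$, the standard modules are the relaxed highest-weight modules and their spectral flows. Kawasetsu and Ridout established their characters and structures in \cite{KR1} and predicted that the picture would persist in higher rank. They also compared their method with that of Adamovi\'c \cite{Ada}, anticipated in \cite{Sem}, who inverts quantum hamiltonian reduction by embedding $\LL_k(\sln{2})$ into the tensor product of a Virasoro vertex algebra and a free field algebra. Restriction along such an embedding yields explicit modules. It does not by itself say whether they are generically simple, nor whether any simple modules are missed.

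These questions are more pressing in higher rank. The simple modules with finite-dimensional weight spaces have been classified \cite{FT,KR2}. However, $\LL_k(\g)$ usually has many simple relaxed modules with infinite-dimensional weight spaces \cite{AFR,ACG}, as well as modules that are not weight modules at all. Inverse reduction is the main proposal for reaching them. It has been constructed for $\sln{3}$ \cite{AKR1,ACG}, for the hook-type W-algebras of $\sln{n}$ \cite{Feh} and, by Butson and Nair, between all comparable W-algebras of type $A$ at generic level \cite{BN}. That it produces every simple module is known, as far as we are aware, only for particular algebras and under the assumption of finite-dimensional weight spaces; see for instance \cite{AKR2}. For $\sln{2}$, it underlies both the determination of the weight category \cite{ACK} and the recent identification of its braided tensor structure \cite{CL}.

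The purpose of this article is to prove that inverse reduction misses nothing, in arbitrary rank and for arbitrary weak modules. The mechanism has two parts. First, the target of an inverse reduction is obtained from its source by successively inverting fields $a(z)$ whose modes commute. Second, no simple module is lost when such a field is inverted. This is in contrast with rings, where inverting an element destroys the torsion modules. For a field, it suffices to invert the first coefficient of $a(z)$ that does not act nilpotently. We show that such a coefficient always exists by bounding the order to which a field of $\LL_k(\g)$ can vanish on a vector.

Several ingredients have well-known precedents. Localising free fields goes back to the chiral de Rham complex \cite{MSV}. Inverting the highest root current is the starting point of \cite{BMR}, while \cite{BN} localises sheaves of $\hbar$-adic vertex algebras. Our row-by-row procedure for $\sln{n}$ is modelled on those of Gelfand and Kirillov \cite{GK} and of Bernstein and Zelevinsky \cite{BZ}. Recovering simple modules as socles of localisations is Block's idea \cite{Blo}, and polynomial interpolation in the power of a root vector is Mathieu's \cite{Mat}.

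\subsection{Main results} \label{sec:results}

Throughout, ``module'' means weak module: no grading or finiteness is assumed. We work with a simple Lie algebra $\g$, a nilpotent element $f \in \g$ and an integer $d$ in one of the following two situations.
\begin{itemize}
\item[(A)] $\g = \sln{n}$, $f$ is arbitrary and $d$ is the rank of the matrix $f$.
\item[(M)] $\g$ is arbitrary, $f$ is a minimal nilpotent and $d=1$.
\end{itemize}
Let $2r$ be the dimension of the adjoint orbit of $f$. We write $\VV^k(\g)$ for the universal affine vertex algebra, $H_f$ for quantum hamiltonian reduction, $\WW^k(\g,f) = H_f(\VV^k(\g))$ for the universal W-algebra and $\WW_k(\g,f)$ for its simple graded quotient. Let $\GG$ be the $\beta\gamma$ ghost vertex algebra and $\Pi = \GG[\gamma^{-1}]$ its localisation, which is the lattice-type algebra $\Pi(0)$ of \cite{Ada}. Set
\begin{equation}
\FF = \Pi^{\otimes d} \otimes \GG^{\otimes (r-d)}.
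\end{equation}

The first result (Theorems~\ref{thm:chain} and \ref{thm:embed}) constructs inverse reduction at every level, the critical one included.

\begin{mtheorem} \label{mt:1}
Let $k \in \CC$ and let $\VV$ be $\VV^k(\g)$ or $\LL_k(\g)$. There is a chain of vertex algebras $\VV = \BB_0, \BB_1, \dots, \BB_d$ with
\begin{equation}
\BB_s = \BB_{s-1}[a_s^{-1}] \qquad \text{and} \qquad \BB_d \cong H_f(\VV) \otimes \FF.
\end{equation}
It gives an embedding $\VV^k(\g) \hookrightarrow \WW^k(\g,f) \otimes \FF$ and, whenever $H_f(\LL_k(\g)) \neq 0$, an embedding
\begin{equation} \label{eq:embed}
\LL_k(\g) \hookrightarrow \WW_k(\g,f) \otimes \FF.
\end{equation}
In case \textup{(M)}, the latter condition holds exactly when $k \notin \ZZ_{\ge 0}$.
\end{mtheorem}

Some restriction on $(\g,f)$ is unavoidable. By a theorem of \cite{CKPR}, no such chain exists for $\VV^k(\g)$ and principal $f$ in types $B_n$ ($n \ge 3$), $D_n$ ($n \ge 4$), $E_n$ or $F_4$ (Proposition~\ref{prop:nogo}).

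Assume from now on that $H_f(\LL_k(\g)) \neq 0$. A \emph{standard module} is a simple module over $\WW_k(\g,f) \otimes \FF$. Its \emph{socle} is always taken over $\LL_k(\g)$, using \eqref{eq:embed}. Our central result is Theorem~\ref{thm:socle}.

\begin{mtheorem} \label{mt:2}
Every simple weak $\LL_k(\g)$-module embeds in a standard module, and this standard module is unique up to isomorphism. The socle of a standard module is either zero or simple. Taking socles is therefore a bijection from the isomorphism classes of standard modules with non-zero socle to those of all simple weak $\LL_k(\g)$-modules.
\end{mtheorem}

When $\VV^k(\g)$ is simple, for example when $k$ is irrational, this covers every simple smooth level-$k$ module of the affine Lie algebra.

The third result (Theorems~\ref{thm:almost}, \ref{thm:adm} and \ref{thm:hol}) concerns case (A). The zero modes of $\FF$ generate the algebra $\DD$ of differential operators on $(\CC^{\times})^d \times \CC^{r-d}$. A simple positive-energy $\WW_k(\g,f)$-module $\cL$ and a simple $\DD$-module $\cX$ determine a standard module $\N(\cL,\cX)$. Up to a fixed spectral flow, it is a positive-energy $\LL_k(\sln{n})$-module.

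\begin{mtheorem} \label{mt:3}
The $\LL_k(\sln{n})$-module $\N(\cL,\cX)$ is simple if and only if its ground states form a simple $\sln{n}$-module. Suppose moreover that $k = -n + \frac{u}{v}$ is admissible and that $f$ lies in the largest orbit with $f^v = 0$. Then:
\begin{itemize}
\item Every standard module is the tensor product of one of the finitely many simple modules of the rational vertex operator algebra $\WW_k(\sln{n},f)$ with a simple $\FF$-module. The latter is induced from a simple module over a localised Weyl algebra of finite rank.
\item If $\cX$ is holonomic, then $\N(\cL,\cX)$ has non-zero socle. Furthermore, $\N(\cL,\cX x^{\sigma})$ is a simple $\LL_k(\sln{n})$-module for all $\sigma \in \CC^d$ outside a countable union of hypersurfaces. Here, $x_1,\dots,x_d$ are the coordinates on $(\CC^{\times})^d$.
\end{itemize}
\end{mtheorem}

We do not determine, for arbitrary standard modules, which socles are non-zero. Main Theorem~\ref{mt:2} thus supplies complete invariants and a realisation for every simple module, but not a closed description of the set of invariants that occur.

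\subsection{Outline}

Section~\ref{sec:loc} develops localisation for vertex algebras and their modules. In Section~\ref{sec:split}, we show that inverting a suitable current splits off free fields and leaves a BRST cohomology behind. This is iterated in Section~\ref{sec:inverse} to prove Main Theorem~\ref{mt:1}. Section~\ref{sec:simple} contains the bound on orders of vanishing and the proof of Main Theorem~\ref{mt:2}. Relaxed modules are treated in Section~\ref{sec:relaxed} and admissible levels in Section~\ref{sec:adm}.

\section{Localised vertex algebras} \label{sec:loc}

Let $\VV$ be a vertex algebra with vacuum $\vac$. The field of $v \in \VV$ is written $v(z) = \sum_n v_{(n)} z^{-n-1}$, and $v[n] = v_{(-n-1)}$ denotes its coefficient of $z^n$.

\begin{definition}
An element $a \in \VV$ is \emph{localisable} if, for each $n \ge 0$, the mode $a_{(n)}$ annihilates $a$ and acts locally nilpotently on $\VV$.
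\end{definition}

We fix such an $a$. Its modes commute on every module.

\subsection{Localising modules}

Each $v \in \VV$ is annihilated by all but finitely many of the $a_{(n)}$ with $n \ge 0$, hence by every sufficiently long product of them. By the commutator formula, $\ad x$ therefore acts nilpotently on $v(z)$ for each mode $x$ of $a$. We thus have
\begin{equation} \label{eq:ore}
v(z) \, x^j = \sum_{i \ge 0} \binom{j}{i} x^{j-i} (-\ad x)^i \bigl(v(z)\bigr),
\end{equation}
where the number of non-zero terms is bounded independently of $j$. When $x$ is invertible, this holds for all $j \in \ZZ$.

If $x$ is invertible on a vector space $\N$, call a function $\varphi \colon \ZZ \to \N$ \emph{$x$-polynomial} if $x^{-j} \varphi(j)$ is a polynomial in $j$. Such a function is zero as soon as it vanishes for $j \ge 0$. By \eqref{eq:ore}, applying a mode of $\VV$ preserves $x$-polynomiality.

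\begin{lemma} \label{lem:locmod}
If $\M$ is a $\VV$-module and $x$ is a mode of $a$, then $\M[x^{-1}] = \CC[x^{\pm 1}] \otimes_{\CC[x]} \M$ is a $\VV$-module and $\M \to \M[x^{-1}]$ is a homomorphism.
\end{lemma}
\begin{proof}
As $\ad x$ is locally nilpotent on the Lie algebra of modes of $\VV$, Ore localisation makes $\M[x^{-1}]$ a module over this Lie algebra. The $v(z)$ act as fields, by \eqref{eq:ore}. It remains to check that $(u_{(-1)}v)(z) = \no{u(z)v(z)}$. Apply any coefficient of the difference to $x^j m$, where $m \in \M$. By \eqref{eq:ore}, the sums in the normally ordered product truncate independently of $j$. The result is therefore $x$-polynomial, and it vanishes for $j \ge 0$.
\end{proof}

For $\ell \in \ZZ$, let $\Gamma_{\ell} \M$ consist of the vectors on which every $a[n]$ with $n < \ell$ acts nilpotently. This is a submodule, by \eqref{eq:ore}. The $\Gamma_{\ell} \M$ decrease with $\ell$ and their union is $\M$.

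\begin{definition}
A $\VV$-module $\N$ is \emph{regular of order $\ell$} if $\Gamma_{\ell} \N = \N$ and $a[\ell]$ acts bijectively.
\end{definition}

For example, if $\Gamma_{\ell} \M = \M$, then $\M[a[\ell]^{-1}]$ is regular of order $\ell$. In particular,
\begin{equation}
\VV[a^{-1}] \coloneqq \VV[a[0]^{-1}]
\end{equation}
is regular of order $0$. It vanishes exactly when some $a^j = a[0]^j \vac$ does.

\subsection{Inverting a field}

The following device will be used repeatedly. Given fields whose modes all commute and a vector $m$, let $R_m$ be the algebra generated by these modes, modulo the annihilator of $m$. On a regular module of order $\ell$, we include $a[\ell]^{-1}$ among the generators. The fields become Laurent series in $R_m((z))$, and their normally ordered products become ordinary products.

We also recall the units of $R((z))$, for a commutative ring $R$. A series is invertible if and only if $R$ is a finite product of rings $R^{(\ell)}$ such that, in $R^{(\ell)}$, its coefficient of $z^{\ell}$ is a unit and all its lower coefficients are nilpotent.

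Let $\N$ be regular of order $\ell$ and put $x = a[\ell]$. In $R_m((z))$, we may write $a(z) = z^{\ell} x (1 + \nu(z))$, where $\nu(z)$ is the sum of a nilpotent element and an element of $z R_m[[z]]$. The binomial series then defines fields $a(z)^j$ on $\N$ for all $j \in \ZZ$. Moreover,
\begin{equation} \label{eq:xpoly}
\text{each coefficient of } z^{-j\ell} a(z)^j m \text{ is an $x$-polynomial function of $j$.}
\end{equation}

\begin{proposition} \label{prop:loc}
Let $\VA = \VV[a^{-1}]$.
\begin{enumerate}
\item $\VA$ is a vertex algebra and $\VV \to \VA$ is a homomorphism. It is generated by the image of $\VV$ and an element $a^{-1}$ with field $a(z)^{-1}$. Both $a$ and $a^{-1}$ are localisable in $\VA$.
\item Every regular $\VV$-module is an $\VA$-module on which $a^{-1}$ acts as $a(z)^{-1}$.
\item Every $\VA$-module is a direct sum of modules of this form, one for each order $\ell \in \ZZ$.
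\end{enumerate}
\end{proposition}
\begin{proof}
Let $\N$ be regular of order $\ell$ and let $b(z) = a(z)^{-1}$ on $\N$. We first show that $b(z)$ is local with respect to each $v(w)$. The polar part of $a(z)$ is nilpotent in $R_v((z))$, so the pole of $a(z)^j v$ has order at most some $K$ that is independent of $j \ge 0$. Hence
\begin{equation}
(z-w)^K z^{-j\ell} \, [a(z)^j, v(w)] \, m = 0, \qquad m \in \N,
\end{equation}
for all $j \ge 0$. Every coefficient on the left is $a[\ell]$-polynomial, by \eqref{eq:xpoly} and \eqref{eq:ore}. The identity therefore holds for $j=-1$.

By \cite{Li}, the $v(z)$ and $b(z)$ now generate a vertex algebra $\VA_{\N}$ of fields on $\N$. It receives a homomorphism from $\VV$ and has $\N$ as a module. In it, the modes of $a$ and $b$ commute and $a_{(-1)} b = \vac$.

We claim that $\VA_{\N}$ is a regular $\VV$-module of order $0$. We have $\Gamma_0 \VA_{\N} = \VA_{\N}$, because this subspace contains $\vac$ and is preserved by the modes of $\VV$ and of $b$. If $a[0]$ were not injective, there would then be a non-zero $\phi \in \VA_{\N}$ with $a[n] \phi = 0$ for all $n \le 0$. The field $\phi(z)$ on $\N$ would commute with $a(w)$, hence with $b(w)$, so that $b[n] \phi = 0$ for $n<0$. But then $\phi = a(z) b(z) \phi$ would have no constant term, which is absurd. So $a[0]$ is injective. For any $\phi \in \VA_{\N}$, the series $a(z)$ is a unit of $R_{\phi}((z))$, where $R_{\phi}$ is formed from the modes of $a$ and $b$. The two properties just proved exclude the factors $R_{\phi}^{(\ell')}$ with $\ell' \ne 0$. Thus $a[0]$ is a unit of $R_{\phi}$, which proves the claim.

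It follows that $\VV \to \VA_{\N}$ extends to a $\VV$-module map $\pi_{\N} \colon \VA \to \VA_{\N}$. This map intertwines the coefficients of $a(z)^{-1}$ with the modes of $b$, so it is surjective. For $\N = \VA$, it is also injective, since $v(z) = 0$ on $\VA$ implies that $v = v_{(-1)} \vac$ is zero in $\VA$. This gives the vertex algebra structure in (1). The element $a^{-1}$ is localisable because $a(z)^{-1}$ has nilpotent polar part on each vector of $\VA$. For general $\N$, the map $\pi_{\N}$ preserves the vacuum and intertwines the modes of a set of generators. It is thus a vertex algebra homomorphism, which gives (2).

Finally, let $\N$ be any $\VA$-module. Let $\N^{(\ell)}$ be the intersection of the submodule $\Gamma_{\ell} \N$ defined by $a$ with the submodule $\Gamma_{-\ell} \N$ defined by $a^{-1}$. The description of the units of $R_m((z))$ shows that $\N = \bigoplus_{\ell} \N^{(\ell)}$ and that $\N^{(\ell)}$ is regular of order $\ell$.
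\end{proof}

In particular, a $\VV$-submodule of a regular module of order $\ell$ is an $\VA$-submodule if and only if it is preserved by $a[\ell]^{-1}$. The proposition also has a categorical form. Let $\mathscr{C}_{\ell}$ be the Serre subcategory of $\VV$-modules with $\Gamma_{\ell} \M = \M$.

\begin{corollary} \label{cor:strat}
The category of $\VV[a^{-1}]$-modules is equivalent to $\prod_{\ell \in \ZZ} \mathscr{C}_{\ell} / \mathscr{C}_{\ell+1}$.
\end{corollary}
\begin{proof}
Inverting $a[\ell]$ is an exact functor from $\mathscr{C}_{\ell}$ to the regular modules of order $\ell$. Its kernel is $\mathscr{C}_{\ell+1}$ and its right adjoint, the inclusion, is fully faithful.
\end{proof}

\section{Splitting off free fields} \label{sec:split}

Our convention for $\GG$ is $\beta(z) \gamma(w) \sim (z-w)^{-1}$. The simple vertex algebra $\Pi = \GG[\gamma^{-1}]$ is generated by the commuting, mutually inverse fields $\gamma^{\pm 1}$ and the current $J = \no{\gamma\beta}$. The only further relations are
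\begin{equation} \label{eq:Pi}
J(z) \gamma^{\pm 1}(w) \sim \frac{\pm \gamma^{\pm 1}(w)}{z-w}, \qquad J(z) J(w) \sim \frac{-1}{(z-w)^2}.
\end{equation}

\begin{definition}
A \emph{frame} in $\VV$ consists of elements $a = e_0, e_1, \dots, e_m$, $p_1, \dots, p_m$ and $h$ with the following properties.
\begin{itemize}
\item For some scalars $\kappa$ and $\kappa_i$, with $\kappa_0 = 1$, their only singular operator products are
\begin{equation}
\begin{aligned}
p_i(z) e_i(w) &\sim \frac{a(w)}{z-w}, & h(z) e_i(w) &\sim \frac{\kappa_i e_i(w)}{z-w}, \\
h(z) h(w) &\sim \frac{\kappa}{(z-w)^2}, & h(z) p_i(w) &\sim \frac{(1-\kappa_i) p_i(w)}{z-w}.
\end{aligned}
\end{equation}
\item $h_{(0)}$ is diagonalisable on $\VV$ with integer eigenvalues.
\item Each vector of $\VV$ is annihilated by all sufficiently long products of the modes $e_{i,(n)}$, $p_{i,(n)}$ and $h_{(n+1)}$ with $n \ge 0$.
\end{itemize}
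\end{definition}

Let $\uu$ be the abelian Lie algebra with basis $e_0, \dots, e_m$. Let $\Cl(\uu)$ be the corresponding fermionic ghost system, with generators $\psi_i$ and $\psi^i$ of ghost numbers $-1$ and $1$. We denote by $H(\uu; \VV)$ the cohomology of $\VV \otimes \Cl(\uu)$ with respect to the zero mode of $\sum_i (e_i - \delta_{i,0} \vac) \otimes \psi^i$.

\begin{proposition} \label{prop:split}
Given a frame in $\VV$, the cohomology $H(\uu; \VV)$ is concentrated in degree $0$ and
\begin{equation} \label{eq:split}
\VV[a^{-1}] \cong H(\uu; \VV) \otimes \Pi \otimes \GG^{\otimes m}
\end{equation}
as vertex algebras. The element $a$ corresponds to $\gamma \in \Pi$.
\end{proposition}
\begin{proof}
Put $\VA = \VV[a^{-1}]$. The frame conditions persist in $\VA$. Indeed, the only non-zero commutators between $a[0]$ and the modes in the third condition are $[h_{(n+1)}, a[0]] = a_{(n)}$, which are again such modes. Set
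\begin{equation}
\gamma_i = e_i, \qquad \beta_i = \no{p_i a^{-1}} \quad (1 \le i \le m), \qquad c = \no{a^{-1} \partial a}, \qquad h' = h - \sum_{i=1}^m \kappa_i \no{\gamma_i \beta_i}.
\end{equation}
The $\beta_i$ and $\gamma_i$ satisfy the relations of $\GG^{\otimes m}$ and commute with $a^{\pm 1}$ and $h'$. Since $h'(z) c(w) \sim (z-w)^{-2}$, there is a scalar $t$ for which $J = h' + tc$ and $a^{\pm 1}$ satisfy \eqref{eq:Pi}. We obtain a homomorphism from $\FF' = \Pi \otimes \GG^{\otimes m}$ to $\VA$. Let $\VC$ be the commutant of its image.

For any $v \in \VA$, the series $p_i(z)$ and $a(z)^{\pm 1}$ have nilpotent polar parts in $R_v((z))$. The same is then true of $\beta_i(z)$ and $c(z)$. Moreover, $c(z) = \partial_z \log(1+\nu(z))$ has no residue, so $c_{(0)} = 0$. The algebraic Stone--von Neumann theorem now shows that $\VA$ is generated, over $\GG^{\otimes m}$, by the joint kernel $\VA'$ of the non-negative modes of the $\beta_i$ and $\gamma_i$.

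On $\VA'$, we have $J_{(n)} = h_{(n)} + t c_{(n)}$ for $n \ge 0$. For $n>0$, this is a sum of commuting locally nilpotent operators. Applying the same theorem to the non-degenerate Heisenberg algebra of $J$ and $c$, we see that $\VA'$ is generated by the joint kernel $\VA''$ of their positive modes.

For $v \in \VA''$, the series $c(z) \in R_v((z))$ has no pole. As $\partial a(z)^{\pm 1} = \pm c(z) a(z)^{\pm 1}$, neither do the $a(z)^{\pm 1}$. Their constant terms therefore restrict to mutually inverse operators on $\VA''$ that shift the eigenvalue of $J_{(0)} = h_{(0)}$ by $\pm 1$. These eigenvalues are integers and the zero eigenspace is $\VC$. Hence the multiplication map $\VC \otimes \FF' \to \VA$ is surjective. It is injective because $\FF'$ is simple.

It remains to identify $\VC$. The operator $a[0]$ commutes with the differential, and $a[0] - 1$ is its anticommutator with $\psi_{0,(-1)}$. Since localisation is exact, it follows that
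\begin{equation}
H(\uu; \VV) = H(\uu; \VA) = \VC \otimes H(\uu; \FF') = \VC \otimes H(\uu; \GG^{\otimes (m+1)}).
\end{equation}
The last complex is the tensor product of two acyclic resolutions of $\CC$. One is the Koszul complex of a point in the polynomial ring generated by the creation modes of the $\gamma$'s. The other is the polynomial de Rham complex in the creation modes of the $\beta$'s. Thus $H(\uu;\VV) = \VC$.
\end{proof}

By a \emph{grading} of a vertex algebra, we mean one for which $u_{(n)}$ has degree $\Delta(u) - n - 1$, where $\Delta(u)$ is the weight of $u$. If the frame is homogeneous and $\Delta(a) = 0$, then the grading descends to $H(\uu;\VV)$, on setting $\Delta(\psi_i) = \Delta(e_i) = 1 - \Delta(\psi^i)$. The isomorphism \eqref{eq:split} is then graded.

We shall also need to follow Zhu's commutative algebra $\overline{\VV} = \VV / \VV_{(-2)} \VV$ through this construction.

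\begin{lemma} \label{lem:C2}
There is a surjective algebra homomorphism $\pi \colon \overline{\VV} \to \overline{H(\uu;\VV)}$, compatible with all such gradings, with $\pi(e_i) = \delta_{i,0}$. If $v \in \VV$ becomes a cocycle $\hat{v}$ after adding terms involving the fermionic ghosts, then $\pi(v)$ is the class of $\hat{v}$.
\end{lemma}
\begin{proof}
The algebra $\overline{\VA} = \overline{\VC} \otimes \overline{\FF'}$ is generated by $a^{-1}$ and the image of $\overline{\VV}$. Map it onto $\overline{\VC}$ by sending $a$ to $1$ and $J$, the $\beta_i$ and the $\gamma_i$ to $0$. This defines $\pi$. Extend the resulting map $\VA \to \overline{\VC}$ to $\VA \otimes \Cl(\uu)$ by sending all terms involving fermionic ghosts to $0$. The extension annihilates coboundaries, because it annihilates the $e_i - \delta_{i,0}$, and it is the natural projection on $\VC$. The last assertion follows.
\end{proof}

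\section{Inverse reduction} \label{sec:inverse}

In this section, $\VV$ is $\VV^k(\g)$ or $\LL_k(\g)$. We prove the following.

\begin{theorem} \label{thm:chain}
In cases \textup{(A)} and \textup{(M)}, there are vertex algebras $\VV = \BB_0, \dots, \BB_d$ and localisable elements $a_s \in \BB_{s-1}$ such that $\BB_s = \BB_{s-1}[a_s^{-1}]$ and $\BB_d \cong H_f(\VV) \otimes \FF$. The modes of $a_1, \dots, a_s$ commute in $\BB_{s-1}$, and $a_s$ corresponds to $\gamma$ in the $s$-th copy of $\Pi$. The construction is compatible with $\VV^k(\g) \twoheadrightarrow \LL_k(\g)$.
\end{theorem}

\subsection{Minimal nilpotents}

Let $\theta$ be the highest root and grade $\g$ by $\frac{1}{2} \theta^{\vee}$. Then $\g_1$ is spanned by a root vector $a$, while the $2h^{\vee} - 4$ roots of $\g_{1/2}$ fall into pairs with sum $\theta$. Choose root vectors $e_i$ and $p_i$ for the two members of each pair so that $[p_i,e_i] = a$. Since $\theta$ is conjugate to a simple root, there is an integral coweight $h$ with $\theta(h) = 1$. These currents form a frame.

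The algebra $\uu$ is the sum of $\g_1$ and a lagrangian subspace of $\g_{1/2}$. Its cohomology is one of the equivalent BRST constructions of the minimal W-algebra \cite{GJ}, and we take it as the definition of $H_f$ in case (M). Theorem~\ref{thm:chain} is then Proposition~\ref{prop:split}.

\subsection{A tower of frames for $\sln{n}$}

Draw the Jordan blocks of $f$ as rows of boxes, aligned on the right. Number the columns from left to right and label the boxes $1, \dots, n$, column by column, in the same direction. The boxes outside the last column are then $1, \dots, d$, and each such box $s$ has a right neighbour $s^+$. Up to conjugacy, $f = \sum_{s \le d} E_{s^+,s}$. The columns define an even good grading for $f$ \cite{EK}. Consequently \cite{KRW}, $H_f(\VV)$ is the BRST cohomology $H(\m;\VV)$ for
\begin{equation}
\m = \operatorname{span} \{E_{ij} : \col i < \col j\} \qquad \text{and the character} \qquad \chi(E_{ij}) = \delta_{j,i^+}.
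\end{equation}
Here, $\dim \m = r$. We decompose $\m$ into matrix rows by setting
\begin{equation}
\uu_s = \operatorname{span} \{E_{sj} : \col s < \col j\} \qquad \text{and} \qquad \m_s = \bigoplus_{t>s} \uu_t.
\end{equation}
Then $\m_0 = \m$, $\m_d = 0$, and $\m_{s-1}$ is the semidirect product of $\m_s$ with the abelian ideal $\uu_s$.

Let $\q_s \subseteq \mathfrak{gl}_n$ consist of the $y \in \operatorname{span}\{E_{ij} : i,j > s\}$ that satisfy $[y,\uu_t] \subseteq \uu_t \cap \ker \chi$ for all $t \le s$. This algebraic subalgebra is spanned by the $E_{ij}$, $i,j>s$, with the following property: if $t \le s$ and $\col t < \col i$, then $\col t < \col j$ and $j \neq t^+$. In particular, $\m_s \subseteq \q_s \subseteq \q_{s-1}$.

We construct vertex algebras $\VV_0, \dots, \VV_d$ such that $\VV_s$ carries currents for $\q_s$ with two properties.
\begin{itemize}
\item Their non-negative modes integrate to an action of the arc group of the connected subgroup of $\mathrm{GL}_n$ with Lie algebra $\q_s$.
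\item Their level is a bilinear form on $\q_s$ that is invariant under the whole diagonal torus of $\mathrm{GL}_n$.
\end{itemize}
Take $\VV_0 = \VV$, with $\q_0 = \mathfrak{gl}_n$ acting through its projection to $\sln{n}$. Given $\VV_{s-1}$, consider
\begin{equation} \label{eq:frame}
a_s = E_{s,s^+}, \qquad e_j = E_{sj}, \qquad p_j = -E_{j,s^+}, \qquad h = -E_{s^+,s^+},
\end{equation}
where $\col j > \col s$ and $j \neq s^+$. These all lie in $\q_{s-1}$. The two properties show that their currents form a frame, with $\kappa_j = 0$ and $\uu = \uu_s$. We put $\VV_s = H(\uu_s; \VV_{s-1})$.

For $y \in \q_s$, let $\hat{y}$ be the sum of the current $y$ and the ghost bilinear that implements $\ad y$ on $\Cl(\uu_s)$. It is a cocycle, because $\chi([y,\uu_s]) = 0$ and, by torus invariance, the level pairs $\q_s$ trivially with $\uu_s$. The classes of the $\hat{y}$ are currents for $\q_s$ in $\VV_s$. Their level is shifted by the trace form of $\uu_s$, and integrability is inherited from $\VV_{s-1} \otimes \Cl(\uu_s)$. This completes the construction.

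Proposition~\ref{prop:split} gives $\VV_{s-1}[a_s^{-1}] \cong \VV_s \otimes \FF_s$, where $\FF_s = \Pi \otimes \GG^{\otimes (\dim \uu_s - 1)}$. Hence the algebras
\begin{equation}
\BB_s = \VV_s \otimes \FF_s \otimes \dots \otimes \FF_1
\end{equation}
form a chain of localisations ending in $\VV_d \otimes \FF$. It remains to show that $\VV_d \cong H_f(\VV)$.

\subsection{Identifying the W-algebra}

This is an instance of reduction by stages; compare \cite{GJ}. The double complexes involved are unbounded, so we first find gradings that control them.

For $0 \le s \le d$, let $w_s(i)$ be the number of boxes $t \le s$ that lie in the row of $i$, weakly to the right of $i$. Grade $\VV$ by
\begin{equation}
\Delta_s(E_{ij}) = 1 + w_s(j) - w_s(i).
\end{equation}
Thus $\Delta_0$ is the usual grading and $\Delta_d(E_{ij}) = 1 + \col i - \col j$. As $\Delta_s(E_{t,t^+}) = 0$ for $t \le s$, the grading $\Delta_s$ descends to $\VV_0, \dots, \VV_s$. The currents of $\uu_s$ have $\Delta_s = 0$ and those of $\m_s$ have $\Delta_s = 1$.

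\begin{lemma} \label{lem:positive}
For $1 \le s \le d$, the grading $\Delta_s$ is non-negative on $\VV_{s-1}$ and on $\VV_s$.
\end{lemma}
\begin{proof}
The second assertion follows from the first, since $\Delta_s$ is non-negative on $\Cl(\uu_s)$. By induction, we may therefore assume that $\Delta_{s-1} \ge 0$ on $\VV_{s-1}$.

By Lemma~\ref{lem:C2}, $\overline{\VV}_{s-1}$ is generated by the images of the $E_{ij}$ outside $\uu_1 \oplus \dots \oplus \uu_{s-1}$. These have $\Delta_s \ge 0$. Indeed, if $i \ge s$, then $w_s(i) \le 1$. Otherwise, $\col j \le \col i \le \col s$, and so
\begin{equation}
w_s(i) \le \col s - \col i + 1 \le \col s - \col j + 1 \le w_s(j) + 1.
\end{equation}
Suppose now that $\VV_{s-1}$ has a non-zero bihomogeneous vector $v$ with $\Delta_s(v) < 0$, and choose one with $\Delta_{s-1}(v)$ minimal. It vanishes in $\overline{\VV}_{s-1}$, so it is a sum of products $u_{(-2)} u'$ of bihomogeneous vectors. Both factors have smaller $\Delta_{s-1}$ than $v$ and one of them has $\Delta_s < 0$. This is a contradiction.
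\end{proof}

\begin{lemma} \label{lem:stages}
$H(\m_{s-1}; \VV_{s-1}) \cong H(\m_s; \VV_s)$ as vertex algebras.
\end{lemma}
\begin{proof}
The complex on the left is $K = \VV_{s-1} \otimes \Cl(\uu_s) \otimes \Cl(\m_s)$. Its differential is $D_1 + D_2$. Here, $D_1$ is the differential for $\uu_s$, while $D_2$ is that for $\m_s$, acting on $\VV_{s-1} \otimes \Cl(\uu_s)$ through the currents $\hat{y}$. The two ghost numbers make $K$ a double complex. Write $K^i$ for the part of $\uu_s$-ghost number $i$. By Proposition~\ref{prop:split}, $H(K,D_1)$ is concentrated in degree $i=0$, where it is the complex $\VV_s \otimes \Cl(\m_s)$ on the right.

Let $K' = \bigoplus_{i<0} K^i \oplus \ker (D_1|_{K^0})$. We have homomorphisms of differential graded vertex algebras
\begin{equation}
K \longleftarrow K' \longrightarrow \VV_s \otimes \Cl(\m_s),
\end{equation}
and both induce isomorphisms on $D_1$-cohomology. Now, $D_1$ preserves $\Delta_s$ and $D_2$ does not increase it. The vectors with $\Delta_s \le N$ thus form double subcomplexes, on which the two maps are still $D_1$-quasi-isomorphisms. Both ghost numbers are bounded on these subcomplexes, by Lemma~\ref{lem:positive}. The maps are therefore quasi-isomorphisms for $D_1 + D_2$ on them. Taking the union over $N$ completes the proof.
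\end{proof}

Applying this lemma $d$ times gives $H_f(\VV) \cong \VV_d$. Theorem~\ref{thm:chain} is proved.

\subsection{The embeddings}

We return to treating (A) and (M) together. Denominators may be cleared one stage at a time: any finite subset of $\BB_s$ is carried into the image of $\VV$ by some monomial in $a_1[0], \dots, a_s[0]$. In particular, there are $\nu_t \ge 0$ such that
\begin{equation} \label{eq:y}
y_s = a_1^{\nu_1} \cdots a_{s-1}^{\nu_{s-1}} a_s \in \BB_{s-1}
\end{equation}
lies in the image of $\VV$. This element is invertible in $\BB_s$. If $\BB_d \neq 0$, none of its powers can therefore vanish.

\begin{theorem} \label{thm:embed}
The map $\VV^k(\g) \to \WW^k(\g,f) \otimes \FF$ is injective. If $H_f(\LL_k(\g)) \neq 0$, then $H_f(\LL_k(\g)) = \WW_k(\g,f)$ and $\LL_k(\g) \to \WW_k(\g,f) \otimes \FF$ is injective.
\end{theorem}
\begin{proof}
Take $\VV = \VV^k(\g)$ and suppose inductively that $\VV \subseteq \BB_{s-1}$. If $v \in \VV$ vanishes in $\BB_s$, then $a_s[0]$ is nilpotent in $R_v$. So are the polar parts of $a_1(z), \dots, a_s(z)$. Hence $y_s[0]$ acts nilpotently on $v$. As the associated graded of $\VV^k(\g)$ for the Poincar\'e--Birkhoff--Witt filtration is a polynomial ring, this forces $v=0$.

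Now take $\VV = \LL_k(\g)$. Each non-zero ideal of $\BB_s$ meets the image of $\BB_{s-1}$, so the $\BB_s$ are simple by induction. Thus $H_f(\VV)$ is simple. It is a graded quotient of $\WW^k(\g,f)$, because localisation is exact. Injectivity follows from the simplicity of $\VV$.
\end{proof}

In type $A$, the simplicity of $H_f(\LL_k(\g))$ is due to Arakawa \cite{Ara11}. In case (M), this reduction vanishes exactly when the highest root current is nilpotent, that is, when $k \in \ZZ_{\ge 0}$. This completes the proof of Main Theorem~\ref{mt:1}.

The obstruction in other types is the one that Premet used to disprove the Gelfand--Kirillov conjecture for them \cite{Pre}.

\begin{proposition} \label{prop:nogo}
Let $\g$ be of type $B_n$ \textup{(}$n \ge 3$\textup{)}, $D_n$ \textup{(}$n \ge 4$\textup{)}, $E_n$ or $F_4$ and let $f$ be principal. No finite chain of localisations leads from $\VV^k(\g)$ to $\WW^k(\g,f) \otimes \Pi^{\otimes d} \otimes \GG^{\otimes (r-d)}$, for any $d$.
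\end{proposition}
\begin{proof}
Call the last algebra $\BB$. Given such a chain, $\overline{\BB}$ would be a quotient of a localisation of $\overline{\VV^k(\g)} = \CC[\g^*]$. Both $\overline{\BB}$ and $\CC[\g^*]$ are domains of dimension $\dim \g$, so their Poisson fields of fractions would be isomorphic. That of $\overline{\BB}$ is purely transcendental over its Poisson centre, which is the fraction field of $\overline{\WW^k(\g,f)}$. In the listed types, however, $\CC(\g^*)$ is not purely transcendental over its subfield of invariants \cite{CKPR}.
\end{proof}

\section{Simple weak modules} \label{sec:simple}

From now on, $\VV = \LL_k(\g)$ and $H_f(\VV) \neq 0$, so that $\VV = \BB_0 \subset \dots \subset \BB_d = \WW_k(\g,f) \otimes \FF$. Corollary~\ref{cor:strat} leaves open the possibility of non-zero modules that lie in every $\mathscr{C}_{\ell}$. We first exclude these.

\subsection{A bound on zeroes}

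For a Laurent series, let $\ord$ denote the lowest exponent of $z$ that occurs, with $\ord 0 = \infty$. Let $\VV_{\le \Delta}$ be the span of the vectors of weight at most $\Delta$ in the usual grading.

\begin{lemma} \label{lem:bound}
Let $m \neq 0$ be a vector in a $\VV$-module, and let $p \ge 0$ be such that $x_{(n)} m = 0$ for all $x \in \g$ and $n \ge p$. Then
\begin{equation}
\ord u(z) m \le p \Delta \qquad \text{for all non-zero } u \in \VV_{\le \Delta}.
\end{equation}
\end{lemma}
\begin{proof}
We induct on $\Delta$. If $x_{(j)} u = 0$ for all $x \in \g$ and $j \ge 1$, then $u$ is a multiple of $\vac$, because $\VV$ is simple, and the order is $0$.

Otherwise, choose $x$ and the largest $j \ge 1$ for which $u' = x_{(j)} u$ is non-zero. The commutator formula, applied to the polynomial $t^p (t-z)^j$, gives
\begin{equation}
\sum_{i=0}^{j} \binom{j}{i} (-z)^{j-i} \, [x_{(p+i)}, u(z)] = z^p u'(z).
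\end{equation}
Apply this to $m$. As $x_{(p+i)} m = 0$, the left-hand side has order at least $\ord u(z) m$. Since $u' \in \VV_{\le \Delta - 1}$, the right-hand side has order at most $p + p(\Delta - 1)$.
\end{proof}

\begin{proposition} \label{prop:separated}
There is no non-zero vector in a $\BB_{s-1}$-module on which every mode of $a_s$ acts nilpotently.
\end{proposition}
\begin{proof}
Suppose that $m$ is such a vector. Choose $p$ as in Lemma~\ref{lem:bound} and $\Delta$ such that the element $y = y_s$ of \eqref{eq:y} lies in $\VV_{\le \Delta}$. Every coefficient of $y(z) \in R_m((z))$ is nilpotent, since this series is a multiple of $a_s(z)$. Write $y(z) = y'(z) + y''(z)$, where $y'(z)$ collects the finitely many terms of exponent at most $p\Delta$. Then $y'(z)$ is nilpotent, so the binomial theorem gives
\begin{equation}
\ord y(z)^N m \ge N (p\Delta + 1) - C,
\end{equation}
with $C$ independent of $N$. On the other hand, $y^N$ is a non-zero element of $\VV_{\le N\Delta}$. This contradicts Lemma~\ref{lem:bound} for $N > C$.
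\end{proof}

\subsection{Socles of standard modules}

Let $\N$ be a standard module. Each $a_s$ is localisable in $\BB_d$ and $\BB_d[a_s^{-1}] = \BB_d$. By Proposition~\ref{prop:loc}, $\N$ is therefore regular with respect to $a_s$, of some order $\ell_s$. Put $x_s = a_s[\ell_s]$ and $x^{\nu} = x_1^{\nu_1} \cdots x_d^{\nu_d}$. These operators commute and are invertible on $\N$.

\begin{lemma} \label{lem:uniform}
Let $\cS$ be a non-zero $\VV$-submodule of $\N$. For each $m \in \N$, there is $\nu \in \ZZ_{\ge 0}^d$ with $x^{\nu} m \in \cS$. Moreover, any two non-zero $\VV$-submodules of $\N$ have non-zero intersection.
\end{lemma}
\begin{proof}
Put $\cS_0 = \cS$ and $\cS_s = \bigcup_{j \ge 0} x_s^{-j} \cS_{s-1}$. By Lemma~\ref{lem:locmod} and Proposition~\ref{prop:loc}, $\cS_s$ is a $\BB_s$-submodule. Hence $\cS_d = \N$, which gives the first claim. The second follows because $\cS \mapsto \cS_d$ commutes with finite intersections.
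\end{proof}

\begin{theorem} \label{thm:socle}
Every simple $\VV$-module embeds in a standard module, and the latter is unique up to isomorphism of $\BB_d$-modules. The socle of a standard module $\N$ is zero or simple. For any non-zero $m \in \N$, it is equal to
\begin{equation}
\bigcap_{\nu \in \ZZ_{\ge 0}^d} \VV \cdot x^{\nu} m.
\end{equation}
\end{theorem}
\begin{proof}
Let $\M = \M_0$ be a simple $\VV$-module and suppose that we have constructed a simple $\BB_{s-1}$-module $\M_{s-1} \supseteq \M$. Each submodule $\Gamma_{\ell} \M_{s-1}$, defined using $a_s$, is $0$ or $\M_{s-1}$. It is $\M_{s-1}$ for $\ell \ll 0$, but not for every $\ell$, by Proposition~\ref{prop:separated}. Let $\ell$ be maximal with $\Gamma_{\ell} \M_{s-1} = \M_{s-1}$. Then $a_s[\ell]$ is injective, so
\begin{equation} \label{eq:step}
\M_s = \M_{s-1}[a_s[\ell]^{-1}]
\end{equation}
contains $\M_{s-1}$. It is a $\BB_s$-module by Proposition~\ref{prop:loc}. A non-zero $\BB_s$-submodule meets $\M_{s-1}$, hence contains it, hence is all of $\M_s$. So $\M_s$ is simple. After $d$ steps, we reach a standard module $\M_d \supseteq \M$.

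Suppose that $\M$ also embeds in a standard module $\N$, with orders $\ell_1, \dots, \ell_d$. If the embedding has been extended to a $\BB_{s-1}$-module embedding of $\M_{s-1}$, then $\ell = \ell_s$ in \eqref{eq:step}. It therefore extends to a $\BB_s$-module embedding of $\M_s$. Thus $\M_d$ embeds in $\N$, and the two coincide because $\N$ is simple.

The assertions about the socle follow from Lemma~\ref{lem:uniform}.
\end{proof}

\begin{example}
Let $\g$ belong to Deligne's series $A_1$, $A_2$, $G_2$, $D_4$, $F_4$, $E_6$, $E_7$, $E_8$ and let $k = -\frac{1}{6} h^{\vee} - 1$. The simple minimal W-algebra is then $\CC$ \cite{AM}, and \eqref{eq:embed} is a free field realisation of the kind found in \cite{BMR}. Theorem~\ref{thm:socle} says that it accounts for all simple modules. For instance, every simple weak $\LL_{-6}(E_8)$-module is the socle of a unique simple module over $\Pi \otimes \GG^{\otimes 28}$.
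\end{example}

\section{Relaxed highest-weight modules} \label{sec:relaxed}

We now specialise to case (A) and use the grading $\Delta = \Delta_d$. It extends to $\BB_d$ and restricts to the usual grading of the W-algebra. The free field generators are homogeneous of integer weight, and $\Delta(a_s) = 0$. A module is \emph{positive-energy} if it has a compatible $\ZZ_{\ge 0}$-grading with non-zero part of degree $0$. This part is its space of \emph{ground states}.

On $\VV$, the grading $\Delta$ differs from the usual one by an integral coweight. Spectral flow by this coweight turns our positive-energy modules into positive-energy modules in the usual sense. In particular, $\sln{n}$ acts on their ground states through the current modes of degree zero. When the ground states form a simple weight module that generates, the result is a relaxed highest-weight module in the sense of \cite{KR1}.

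The degree-zero modes of the free fields, together with the inverses of the $x_s = a_s[0]$, generate the algebra $\DD$ of differential operators on $(\CC^{\times})^d \times \CC^{r-d}$. Let $\cP$ be the Fock module of the remaining modes. For any $\DD$-module $\cX$, Proposition~\ref{prop:loc} makes $\cP \otimes \cX$ an $\FF$-module. If $\cL$ is a simple positive-energy $\WW_k(\sln{n},f)$-module with ground states $\cL_0$, we set
\begin{equation}
\N(\cL,\cX) = \cL \otimes \cP \otimes \cX.
\end{equation}
Its space of ground states is $\cT = \cL_0 \otimes \cX$. It is a standard module when $\cX$ is simple, by Schur's lemma in countable dimension. The following property is called almost-irreducibility in \cite{AKR1}, where it is established for the Bershadsky--Polyakov algebras.

\begin{theorem} \label{thm:almost}
Let $\cX$ be simple. Every non-zero $\VV$-submodule of $\N(\cL,\cX)$ meets $\cT$, and $\cT$ generates $\N(\cL,\cX)$ over $\VV$. Consequently, $\N(\cL,\cX)$ is a simple $\VV$-module if and only if $\cT$ is a simple $\sln{n}$-module. Its socle is non-zero if and only if $\cT$ has a simple $\sln{n}$-submodule.
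\end{theorem}
\begin{proof}
The first claim follows from Lemma~\ref{lem:uniform}, because the $x^{\nu}$ preserve $\cT$.

For the second, replace $\cX$ by $\DD$ itself and let $\cS \subseteq \N(\cL,\DD)$ be the $\VV$-submodule generated by the ground states. Right multiplication by $\DD$ commutes with $\BB_d$ and so preserves $\cS$. Let $\rho_s$ denote right multiplication by $x_s$. Since $\ad x_s$ is locally nilpotent on $\DD$, the sum in
\begin{equation}
x_s^{-1} = \sum_{i \ge 0} \rho_s^{-i-1} (\rho_s - x_s)^i
\end{equation}
is finite on each vector. If $\cS$ is a $\BB_{s-1}$-submodule, it is thus preserved by $x_s^{-1}$ and is a $\BB_s$-submodule. By induction, it is a $\BB_d$-submodule containing the ground states, so $\cS = \N(\cL,\DD)$. Applying $- \otimes_{\DD} \cX$ proves the second claim.

Finally, the $\VV$-module generated by an $\sln{n}$-submodule $\cT' \subseteq \cT$ meets $\cT$ in $\cT'$, by the Poincar\'e--Birkhoff--Witt theorem. The remaining claims follow.
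\end{proof}

Combining the last observation with Lemma~\ref{lem:uniform}, we obtain two facts for later use. Any two non-zero $\sln{n}$-submodules of $\cT$ have non-zero intersection. Moreover, given $\xi \in \cT$, each of them contains $x^{\nu} \xi$ for some $\nu \in \ZZ_{\ge 0}^d$.

\section{Application to admissible-level $\LL_k(\sln{n})$-modules} \label{sec:adm}

Let $k$ be a non-integral admissible level for $\sln{n}$:
\begin{equation}
k + n = \frac{u}{v}, \qquad u \in \ZZ_{\ge n}, \quad v \in \ZZ_{\ge 2}, \quad \gcd \{u,v\} = 1.
\end{equation}
Choose $f$ to have as many Jordan blocks of size $v$ as possible and at most one smaller block. In particular, $f$ is principal when $v \ge n$. We use the following published results.
\begin{itemize}
\item $H_f(\LL_k(\sln{n}))$ is non-zero and $C_2$-cofinite \cite{Ara15a}.
\item $\WW = \WW_k(\sln{n},f)$ is rational \cite{Ara15b,AvE}. Hence \cite{ABD}, every weak $\WW$-module is a direct sum of simple ones. There are finitely many of these, each positive-energy with finite-dimensional graded pieces.
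\item The Zhu algebra of $\LL_k(\sln{n})$ is a finite product of simple quotients of the enveloping algebra $\UU = \UU(\sln{n})$ \cite{AvE}.
\end{itemize}

\begin{theorem} \label{thm:adm}
Every simple weak $\LL_k(\sln{n})$-module is the socle of $\cL \otimes \mathcal{Y}$ for a unique simple $\WW$-module $\cL$ and a unique simple $\FF$-module $\mathcal{Y}$. The module $\mathcal{Y}$ has orders $\ell_1, \dots, \ell_d \in \ZZ$. It is the tensor product of a Fock module for all but finitely many of the free field modes with a simple module over the differential operators on $(\CC^{\times})^d \times \CC^{r'}$, for some finite $r'$.
\end{theorem}
\begin{proof}
Decomposing a standard module into $\WW$-isotypic components shows that it has the form $\cL \otimes \mathcal{Y}$. The first claim is then Theorem~\ref{thm:socle}.

Choose $p > \max_s \lvert \ell_s \rvert$ so that some non-zero vector of $\mathcal{Y}$ is annihilated by all $\beta_{(j)}$ and $\gamma_{(j)}$ with $j \ge p$. By simplicity, these modes act locally nilpotently on $\mathcal{Y}$, as do the $a_s[j]$ with $j < \ell_s$. They all commute. By the Stone--von Neumann theorem, they and their conjugate modes split off a Fock module as a tensor factor. The finitely many remaining modes and the $a_s[\ell_s]^{-1}$ generate the stated algebra of differential operators. The other factor is simple over it, by Proposition~\ref{prop:loc}.
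\end{proof}

We finish with existence and generic simplicity. For $\sigma \in \CC^d$, let $\cX x^{\sigma}$ be the twist of the $\DD$-module $\cX$ by the automorphism $\partial_{x_s} \mapsto \partial_{x_s} + \sigma_s x_s^{-1}$, $s \le d$. The argument below adapts Bernstein's proof of the existence of $b$-functions.

\begin{theorem} \label{thm:hol}
Let $\cL$ be a simple $\WW$-module and $\cX$ a simple holonomic $\DD$-module. Then $\N(\cL,\cX)$ has non-zero socle. Moreover, $\N(\cL,\cX x^{\sigma})$ is a simple $\LL_k(\sln{n})$-module for all $\sigma$ outside a countable union of hypersurfaces in $\CC^d$.
\end{theorem}
\begin{proof}
The action of $\UU$ on the ground states of $\N(\cL,\DD)$ commutes with right multiplication by $\DD$. It is thus given by a homomorphism $\varphi \colon \UU \to \End(\cL_0) \otimes \DD$, which also gives the action on $\cT = \cL_0 \otimes \cX$. The target is a simple ring, so it acts faithfully on $\cT$. As $\cT$ is an indecomposable module over the Zhu algebra, $\varphi(\UU)$ is a simple ring.

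Next, clear denominators so that $a^{\nu} = a_1^{\nu_1} \cdots a_d^{\nu_d}$ and its normally ordered products with the $2r$ free field generators all lie in $\VV$. Their degree-zero modes act on the ground states through $\varphi(\UU)$. They are differential operators whose principal symbols are $x^{\nu}$ and the products of $x^{\nu}$ with the $2r$ coordinates on the cotangent bundle. Hence $\varphi(\UU)$ has Gelfand--Kirillov dimension at least $2r$.

Gabber's inequality \cite[Ch.~9]{KL} states that a finitely generated $\UU$-module has Gelfand--Kirillov dimension at least half that of $\UU$ modulo its annihilator. Every non-zero finitely generated subquotient of $\cT$ therefore has dimension at least $r$. On the other hand, $\cX$ is holonomic and $\cL_0$ is finite-dimensional. So $\cT$ has an exhaustive filtration with $\sln{n} \cT_j \subseteq \cT_{j+1}$ and $\dim \cT_j \le C (j+1)^r$. Multiplicities in dimension $r$ are additive positive integers, so $\cT$ has length at most $r! \, C$. In particular, it has a simple submodule. Theorem~\ref{thm:almost} now gives the first claim.

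For the second, regard the $\sigma_s$ as indeterminates and extend scalars to $\KK = \CC(\sigma)$. The preceding arguments apply to $\cT_{\KK} = \KK \otimes \cT x^{\sigma}$, which therefore has a unique simple submodule $\cS$. For $\nu \in \ZZ^d$, the semilinear bijection
\begin{equation}
\tau_{\nu} \colon g(\sigma) \, \xi \, x^{\sigma} \longmapsto g(\sigma + \nu) \, (x^{\nu} \xi) \, x^{\sigma}, \qquad g \in \KK, \quad \xi \in \cT,
\end{equation}
commutes with $\End(\cL_0) \otimes \DD$ and so preserves $\cS$. For each $\xi \in \cT$, some $(x^{\nu} \xi) x^{\sigma} = \tau_{\nu}(\xi x^{\sigma})$ lies in $\cS$. Hence so does $\xi x^{\sigma}$. Thus $\cT_{\KK}$ is simple.

Fix a non-zero $\xi \in \cT$ and a countable basis $\{\xi_i\}$ of $\cT$. For each $i$ and $\nu$, we have
\begin{equation}
\xi_i x^{\sigma} = P_{i,\nu} \, (x^{\nu} \xi) x^{\sigma} \qquad \text{for some } P_{i,\nu} \in \KK \otimes \UU.
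\end{equation}
Specialise $\sigma$ away from the poles of all the $P_{i,\nu}$. Then each $(x^{\nu} \xi) x^{\sigma}$ generates $\cT x^{\sigma}$, while every non-zero submodule contains one of these vectors. So $\cT x^{\sigma}$ is simple, and Theorem~\ref{thm:almost} completes the proof.
\end{proof}

\begin{example}
For $n=2$, we have $d = r = 1$ and $\WW$ is the Virasoro minimal model with parameters $u$ and $v$. Take $\cX = \CC[x^{\pm 1}]$. The modules $\N(\cL,\cX x^{\sigma})$ are, up to spectral flow, generically simple relaxed highest-weight modules. Their non-zero string functions are the character of $\cL$ divided by the square of Dedekind's eta function, in agreement with \cite{Ada,KR1}. Theorem~\ref{thm:adm} adds that, once arbitrary simple $\Pi$-modules are allowed, the same construction contains every simple weak $\LL_k(\sln{2})$-module as a socle exactly once.
\end{example}

\end{document}
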